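\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\pp}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ma}{\widetilde\alpha}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}

\title{The sup norm of almost all cusp forms on $\Sp_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

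\begin{abstract}
We show that almost all Hecke--Maass cusp forms for $\Sp_6(\Z)$ have sup norm $\lambda^{7/2+o(1)}$. In mean square, we determine the exact exponent on infinite families of arithmetic locally symmetric spaces of rank three and on $G_2$. For all split simple groups but four, we determine it up to a term linear in the rank.
\end{abstract}

\maketitle

Let $\phi$ be an $L^2$-normalized Laplace eigenfunction, of eigenvalue $\lambda$, on a Riemannian manifold $X$. On a fixed compact set one has H\"ormander's bound
\begin{equation}\label{A}\tag{A}
|\phi(x)|\ll\lambda^{(\dim X-1)/4}.
\end{equation}
The sup norm problem asks for the true growth exponent of $\|\phi\|_\infty$. For Maass cusp forms there are many upper and lower bounds, but they do not meet. On the modular surface, for example, the results of \cite{IS,Sa} leave the exponent between $1/12$ and $5/24$. By contrast, the exponent is known for holomorphic eigenforms of large weight \cite{Xi}.

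Brumley and Templier \cite{BT} discovered that in higher rank a cusp form can be far larger in the cusp than \eqref{A} suggests. On $\mathrm{GL}_n$ they proved $\|\phi\|_\infty\gg\lambda^{n(n-1)(n-2)/24-\eps}$, and they showed that the caustics of the Toda lattice can increase the exponent further. The upper bound of Blomer, Harcos and Maga \cite{BHM} has exponent $n^3/16+O(n^2)$. Felber and T\'oth \cite{FT} recently reduced the gap to $O(n)$ for the Whittaker function, and pointed out that for cusp forms even the cubic terms do not match.

Two things stand between the lower bounds of \cite{BT} and an exact exponent. One must show that nothing in the cusp is larger than the Whittaker terms, and one must find the worst caustic. We do the first on average over the spectrum, for general groups. We do the second for the root systems $B_3$, $C_3$, $BC_3$ and $G_2$. To our knowledge, this gives the first locally symmetric space on which the sup norm exponent is known for a set of Maass cusp forms of density one.

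\section{Statement of results}

Let $\G$ be a simply connected semisimple group over $\Q$. We assume that $G=\G(\R)$ has simple Lie algebra, and that the $\Q$-rank and the $\R$-rank of $\G$ have a common value $r\ge1$. Let $G=NAK$ be an Iwasawa decomposition attached to a minimal rational parabolic subgroup $\mathbf P$, let $S=G/K$, and let $\Gamma\subset\G(\Q)$ be an arithmetic subgroup. Write $W$ for the Weyl group and $m_\alpha$ for the multiplicity of a restricted root $\alpha$. As in \cite{BT}, where $G$ is split, put
\[
d=\dim N,\qquad \hgt(G)=\sum_{\alpha>0}m_\alpha\hgt(\alpha),\qquad c(G)=\frac{\hgt(G)-d}2 .
\]

Fix an orthonormal basis $\mathcal B$ of $L^2_{\rm cusp}(\Gamma\backslash S)$ consisting of eigenfunctions of the invariant differential operators. We normalize the spectral parameter $\nu_\phi$ so that $\phi$ is tempered when $\nu_\phi\in\fa^*$, where $\fa=\operatorname{Lie}A$. Fix a compact set $\Omega$, with non-empty interior, inside the open positive chamber of $\fa^*$. For large $T$ put
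\[
\mathcal B(T)=\{\phi\in\mathcal B:\nu_\phi\in T\Omega\},\qquad
\mathcal M(T)=\Big(T^{-\dim S}\sum_{\phi\in\mathcal B(T)}\|\phi\|_\infty^2\Big)^{1/2}.
\]
The forms in $\mathcal B(T)$ have eigenvalue $\lambda\asymp T^2$, and $T^{\dim S}$ is the order of magnitude in Weyl's law. Implied constants may depend on $\G$, $\Gamma$, $\Omega$ and $\eps$.

\subsection{The exact exponent on $\Sp_6$}
Here $S$ is the Siegel upper half space of degree three. It has dimension $12$, and $c(G)=13/2$.

\begin{thm}\label{t:main}
Let $\Gamma=\Sp_6(\Z)$ and let $\mathcal B$ consist of Hecke eigenforms. For every $\eps>0$, all but $O(T^{12-\eps})$ of the forms $\phi\in\mathcal B(T)$ satisfy
\[
\lambda^{7/2-\eps}\le\|\phi\|_\infty\le\lambda^{7/2+\eps}.
\]
\end{thm}

By Weyl's law in the form \cite{FM}, the sets $\mathcal B(T)$ account for as large a proportion of the spectrum as we wish. Hence $\|\phi\|_\infty=\lambda^{7/2+o(1)}$ along a density one subsequence of all Hecke--Maass cusp forms, ordered by eigenvalue. The exponent in \eqref{A} is $11/4$.

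\subsection{Mean square sup norms on other groups}
In the next two theorems the upper bounds hold for every $\Gamma$. The lower bounds hold when $\Gamma=\G(\Z)$ for a Chevalley group $\G$, and in general after replacing $\Gamma$ by a suitable subgroup of finite index.

\begin{thm}\label{t:exact}
If the restricted root system is $B_3$, $C_3$, $BC_3$ or $G_2$, then
\[
T^{c(G)+r/6}\ll\mathcal M(T)\ll T^{c(G)+r/6+\eps}.
\]
\end{thm}

In terms of $\lambda$, the exponent is $7/2$ for $\Sp_6(\Z)$ and $8/3$ for $G_2(\Z)$. It is $(3n+2)/4$ for the spin group of a rational quadratic form of signature $(n,3)$ and Witt index $3$, for every $n\ge4$. The theorem also covers $\mathrm{SU}(n,3)$ and $\Sp(n,3)$ for $n\ge3$, and the exceptional tube domain.

Put $\beta_0=r/6$ if $-1\in W$, and $\beta_0=0$ otherwise.

\begin{thm}\label{t:split}
If $\G$ is split and not of type $A_1$, $A_2$, $A_3$ or $B_2$, then
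\[
T^{c(G)+\beta_0}\ll\mathcal M(T)\ll T^{c(G)+r/2+\eps}.
\]
\end{thm}

Since $c(G)\asymp r^3$, the constant introduced in \cite{BT} gives the correct cubic and quadratic terms in every classical family.

\subsection{Singularities of the Toda Lagrangian}
A Whittaker function concentrates on a Lagrangian level set $\Lambda\subset T^*\fa$ of the Toda lattice \cite{BT}. Its size is controlled by the singularities of the projection $\Lambda\to\fa$, which we measure by the complex singularity index $\beta$ defined in \S\ref{s:index}.

\begin{thm}\label{t:sing}
For the root systems $B_3$, $C_3$, $BC_3$ and $G_2$, one has $\beta\le r/6$ at every point of $\Lambda$. This holds for every regular spectral parameter and all values of the coupling constants, including zero.
\end{thm}

In rank three, points of corank two are stable in generic families of Lagrangian mappings. The main step in the proof is that they never occur here when the coupling constants are non-zero.

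\subsection{Lower bounds for individual forms}
For $G$ split and $\psi$ a fixed non-degenerate character of $N$, let $W_\nu$ be the Jacquet integral of the unit spherical vector in the principal series with parameter $\nu$.

\begin{thm}\label{t:jacquet}
If $G$ is split and $\nu\in T\Omega$, then $\|W_\nu\|_\infty\gg T^{c(G)+\beta_0}$.
\end{thm}

The bound $T^{c(G)}$ is proved in \cite{BT} for $\mathrm{PGL}_n$, and for other groups under a hypothesis on the tail of the Jacquet integral. We do not need that hypothesis.

\begin{cor}\label{c:every}
Every Hecke--Maass cusp form $\phi\in\mathcal B(T)$ for $\Sp_{2r}(\Z)$ satisfies
\[
\|\phi\|_\infty\gg\lambda^{r(4r^2-3r+1)/24-\eps}.
\]
\end{cor}

\begin{remark}
{\it i)} Corollary \ref{c:every}, and so the lower bound in Theorem \ref{t:main}, uses Arthur's classification \cite{Ar} and the formula for Whittaker coefficients in the recent preprint of Lapid, Mao and Morimoto \cite{LMM}. None of our other results depends on these.

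{\it ii)} We do not prove the upper bound in Theorem \ref{t:main} for every form. By \eqref{e:LM}, that would imply $L(1,\phi,\Ad)\gg\lambda^{-\eps}$ for all of them, a problem of Landau--Siegel type.

{\it iii)} We do not determine the linear term of the exponent for $\mathrm{GL}_n$, or in any rank greater than three.
\end{remark}

\section{Outline of proofs}

\subsection{Upper bounds}
We cut the cusp into collars on which the simple roots have sizes $T^{\alpha_i(v)}$. On a collar, a form of frequency $T$ is nearly constant along the root directions with $\alpha(v)>1$. We bound its supremum by its mass on the collar, and the average mass by Bessel's inequality. The collar then contributes at most $T^{r+E(v)}$ to $\mathcal M(T)^2$, where
\[
E(v)=\sum_{\alpha>0}m_\alpha|\alpha(v)-1|.
\]
For the groups we consider, this convex function is largest when all simple roots have size $T$, and there it equals $2c(G)$. Near that point only the abelian Fourier coefficients survive. They satisfy the Toda equations, and this improves the factor $T^r$ to $T^{2\beta}$. We never need the non-abelian part of the Fourier expansion, which is why the argument is not confined to $\mathrm{GL}_n$.

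\subsection{Lower bounds}
If $-1\in W$, the Toda Hamiltonians are even in the momentum, and $\Lambda$ contains a point where the whole system is at rest. A bump of width $T^{-2/3}$ placed there is an unusually good quasimode, and this produces the exponent $r/6$. To obtain cusp forms from it we use either a cuspidal representation of a finite group, or the operator of Lindenstrauss and Venkatesh \cite{LV}. For Theorem \ref{t:jacquet} we read off the amplitude of $W_\nu$ where the particles are free, and transport it along $\Lambda$ to the point of rest.

\section{Notation and preliminaries}

\subsection{Roots}
Let $\theta$ be the Cartan involution and $\fg=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition. We identify $\fa$ with $\fa^*$, and write $B_R\subset\fa$ for the ball of radius $R$ and $B=B_1$. The simple roots are $\alpha_1,\dots,\alpha_r$. We write roots additively on $\fa$ and multiplicatively on $A$, and put $\delta(a)=\prod_{\alpha>0}\alpha(a)^{m_\alpha}$. The invariant measure on $S=NA$ is $\delta(a)^{-1}dn\,da$. Let $\fn'$ be the sum of the non-simple positive root spaces, $N'=\exp\fn'$, and $\Gamma_N=\Gamma\cap N$. By our assumption on the ranks, every root space is defined over $\Q$.

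Let $I_1,\dots,I_r$ be real homogeneous generators of the $W$-invariant polynomials on $\fa$, with $I_1(\nu)=|\nu|^2$. We extend them to $K$-invariant polynomials on $\mathfrak p$. Let $D_j$ be the invariant differential operator on $S$ with eigenvalue $I_j(\nu)$ on the function $ne^q\mapsto\delta(e^q)^{1/2}e^{i\langle\nu,q\rangle}$. It is formally self-adjoint, and $D_j\phi=I_j(\nu_\phi)\phi$.

\subsection{The Toda equations}\label{s:toda}
Put $h=1/T$ and $D=-i\partial_q$. Let $\psi(\exp X)=e^{i\ell(X)}$ be a character of $N/N'$, so that $\ell=(\ell_i)$ with $\ell_i\in\fg_{\alpha_i}^*$. Given $a\in A$, we write a $\psi$-equivariant function on $S$ as
\begin{equation}\label{e:Fu}
F(nae^q)=\psi(n)\,\delta(ae^q)^{1/2}u(q).
\end{equation}
Put $\eta_i=h\alpha_i(a)\ell_i$ and $\eta(q)=(e^{\alpha_i(q)}\eta_i)_i$. The numbers $y_i=|\eta_i|$ are the coupling constants.

Represent $D_j$ by an element of $U(\fn)U(\fa)$. One sees that $h^{\deg I_j}D_j$ acts on $u$ by a formally self-adjoint operator $\mathcal P_j$ which is a polynomial in $h$, $\eta(q)$ and $hD$. The difference $\mathcal P_j-I_j(hD)$ vanishes for $\eta=0$ and has order less than $\deg I_j$. In particular
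\[
\mathcal P_1=|hD|^2+\sum_iy_i^2e^{2\alpha_i(q)}.
\]
The function $F$ has spectral parameter $T\mu$ exactly when
\begin{equation}\label{e:toda}
\mathcal P_ju=I_j(\mu)u\qquad(1\le j\le r).
\end{equation}
The semiclassical principal symbol of $\mathcal P_j$ is
\[
P_j(q,p)=I_j(J),\qquad J=p+\sum_ie^{\alpha_i(q)}(X_i-\theta X_i)\in\mathfrak p,
\]
where $X_i\in\fg_{\alpha_i}$ is a fixed multiple of the vector dual to $\eta_i$. The $P_j$ Poisson commute, because the $\mathcal P_j$ commute.

The space $\fa$ and the non-zero $X_i,\theta X_i$ generate a split reductive subalgebra $\mathfrak l$, whose simple roots are the $\alpha_i$ with $y_i\ne0$. Hence the $P_j$ depend on $\eta$ only through the $y_i$, and they are the Toda Hamiltonians of the split group with the same simple roots. Thus the symbols for $BC_3$ are those for $B_3$.

\subsection{The Lagrangian}
For regular $\mu$, let $\Lambda\subset T^*\fa$ be defined by $P_j=I_j(\mu)$ for all $j$.

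\begin{lem}\label{l:smooth}
For all $y_i\ge0$, the differentials $dP_j$ are independent along $\Lambda$. Hence $\Lambda$ is an analytic Lagrangian submanifold.
\end{lem}

\begin{proof}
The gradients of the $I_j$ at $J$ form a basis of its centralizer in $\mathfrak p$, which lies in $\mathfrak l$. Grade $\mathfrak l$ by height, so that $J=J_{-1}+J_0+J_1$. A relation among the $dP_j$ gives a non-zero $Z\in\mathfrak l\cap\mathfrak p$ with $[J,Z]=0$ and $Z_0=Z_{\pm1}=0$. Let $k\ge2$ be least with $Z_k\ne0$. Then $[J_{-1},Z_k]=0$. This is impossible, since $J_{-1}$ is principal nilpotent in $\mathfrak l$ and so $\operatorname{ad}J_{-1}$ is injective in positive degrees.
\end{proof}

When all $y_i>0$, Kostant \cite{Ko} proved that $\Lambda$ is non-empty and that the Hamiltonian flows of the $P_j$ define a simply transitive action of $\R^r$ on it.

\begin{lem}\label{l:rest}
Suppose $-1\in W$. Then the $P_j$ are even in $p$. For every regular $\mu$ there are $y_i>0$, locally continuous in $\mu$, such that $(0,0)\in\Lambda$.
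\end{lem}

\begin{proof}
The $I_j$ have even degree, and replacing $\eta$ by $-\eta$ does not change $P_j$. This gives the first claim. For any $y_i>0$, the involution $\iota(q,p)=(q,-p)$ therefore preserves $\Lambda$ and reverses the flows. If $\iota x=t\cdot x$ with $t\in\R^r$, then $(t/2)\cdot x$ is fixed by $\iota$, so it has $p=0$. Translating $q$, which rescales the $y_i$, we may assume it is $(0,0)$. There $\partial_pP=0$, so $\partial_qP$ is invertible by Lemma \ref{l:smooth}. The implicit function theorem gives the continuity.
\end{proof}

\section{Lagrangian singularities and sup norms}

\subsection{The complex singularity index}\label{s:index}
Let $f$ be a holomorphic function with a critical point, and let $(s+1)\widetilde b(s)$ be the local Bernstein--Sato polynomial of $f$ minus its critical value. The minimal exponent $\ma(f)>0$ is the smallest root of $\widetilde b(-s)$. We use the following facts; see \cite{AGV,St} and \cite[Theorem E]{MP}.
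\begin{enumerate}
\item[(M1)] $\ma(x^k)=1/k$ for $k\ge2$, and $\ma$ is additive for sums of isolated singularities in separate variables.
\item[(M2)] $\ma(f)$ is at least the log canonical threshold of $f$.
\item[(M3)] All nearby critical points of a small deformation of an isolated singularity $f$ have minimal exponent at least $\ma(f)$.
\item[(M4)] Restricting a polynomial to an affine subspace through the point, on which it is not constant, does not increase $\ma$.
\end{enumerate}

Now take a point of $\Lambda$, which after rescaling the $y_i$ is $(0,p_0)$. For all but finitely many real $\kappa$, the components of $\xi=p-\kappa q$ are local coordinates on $\Lambda$. Fix such a $\kappa$. Then $\Lambda$ is locally given by
\[
q=-\nabla f(\xi),
\]
where $f$ is analytic in $\xi$ and in the parameters $(\eta,\mu)$. The function $f$ has a critical point at $p_0$, whose Jacobian ring is the local ring at $p_0$ of the complex fiber
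\begin{equation}\label{e:fiber}
\{p:P_j(0,p)=I_j(\mu)\text{ for all }j\}.
\end{equation}
This fiber is finite, since the leading terms of its equations are the $I_j(p)$. So the critical point is isolated. Its corank is $r-\operatorname{rank}\partial_pP$. We define
\[
\beta=r/2-\ma(f).
\]
By (M1), a point of corank zero has $\beta=0$. A point of corank one and multiplicity $k$ in \eqref{e:fiber} has $\beta=\frac12-\frac1{k+1}$.

\subsection{Uniform estimates}
We need a bound for oscillatory integrals that is uniform under deformation of the phase. For simple and parabolic singularities such bounds are due to Duistermaat \cite{Du} and Colin de Verdi\`ere \cite{CdV}. The following version is obtained from (M1), (M3) and (M4) by the tensor power trick.

\begin{lem}\label{l:uniform}
Let $f(x,s)$ be real analytic near $(0,0)$, and suppose that $f(\cdot,0)$ has an isolated complex critical point at $0$, with minimal exponent $\ma$. There is $k$ such that, for $s$ near $0$ and $b$ supported near $0$,
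\[
\int e^{iTf(x,s)}b(x)\,dx\ll T^{-\ma+\eps}\|b\|_{C^k}.
\]
\end{lem}

\begin{proof}
We first recall the estimate for a fixed phase, which goes back to Malgrange \cite{Ma}. Let $Q$ be a real polynomial and $w\in C_c^\infty$. If $\gamma$ is less than the minimal exponent of $Q$ at each critical point in the support of $w$, then
\begin{equation}\label{e:fixed}
\mathcal I_w(T):=\int e^{iTQ}w\ll T^{-\gamma}.
\end{equation}
To see this, localize near a critical point, where we may assume $Q=0$. There is a differential operator $L(s)$ with $L(s)Q^{s+1}=(s+1)\widetilde b(s)Q^s$. Put $s=n$, multiply by $(iT)^n/(n+1)!$, and sum over $n\ge-1$. With $\vartheta=T\partial_T$ this gives $\widetilde b(\vartheta)e^{iTQ}=L(\vartheta)(iT)^{-1}e^{iTQ}$. Hence
\[
\widetilde b(\vartheta)\mathcal I_w=\sum_j\vartheta^j(T^{-1}\mathcal I_{w_j})
\]
for finitely many new amplitudes $w_j$. All these integrals have termwise differentiable asymptotic expansions in the $T^{-e}(\log T)^j$, with $e$ in a fixed discrete set of positive numbers \cite{AGV,Ma}. If $e$ is the least exponent that occurs for any amplitude, the identity forces $\widetilde b(-e)=0$. This proves \eqref{e:fixed}.

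By finite determinacy and the versality theorem \cite{AGV}, we may assume that $f(x,s)$ is a real polynomial and that the family includes all linear perturbations. Write $b(x)=\chi(x)\int\widehat b(\zeta)e^{i\langle\zeta,x\rangle}d\zeta$ with a fixed cutoff $\chi$. The range $|\zeta|>T^{1/2}$ is negligible for large $k$. In the remaining range, $\zeta/T$ can be absorbed into $s$. So it suffices to bound $\mathcal I(s)=\int e^{iTf(x,s)}\chi(x)\,dx$.

Let $w\ge0$ be a cutoff in $s$, equal to $1$ near $0$. The moment $\int|\mathcal I(s)|^{2n}w(s)\,ds$ is an oscillatory integral with the fixed phase $Q=\sum_{j=1}^{2n}(-1)^jf(x_j,s)$. At a critical point of $Q$, restrict to the subspace where $s$ is constant. By (M4), (M1) and (M3), we get $\ma(Q)\ge2n\ma$. So the moment is $O_n(T^{1-2n\ma})$.

Suppose $V=|\mathcal I(s_0)|\ge T^{-\ma}$. Since $\nabla\mathcal I\ll T$, we have $|\mathcal I|\ge V/2$ on a ball of radius $\gg T^{-\ma-1}$. Hence $V^{2n}\ll_nT^{C-2n\ma}$ with $C$ independent of $n$. Now take $n$ large.
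\end{proof}

\subsection{Solutions of the Toda equations}
We use the semiclassical calculus as in \cite[Appendix E]{DZ}. Functions on $B$ are cut off near the boundary before $\Op$ is applied. The next lemma is the familiar statement that joint eigenfunctions of an integrable system are Lagrangian distributions; compare \cite{TZ}.

\begin{lem}\label{l:normal}
Fix $(\eta_0,\mu_0)$ with $\mu_0$ regular, and a point $(0,p_0)$ of the corresponding $\Lambda$. Let $\chi$ be a symbol supported close to this point. If $(\eta,\mu)$ is close to $(\eta_0,\mu_0)$, and $u$ solves \eqref{e:toda} on $B$ with $\|u\|_{L^2(B)}\le1$, then
\[
\Op(\chi)u(q)=(2\pi h)^{-r/2}e^{i\kappa|q|^2/2h}\int e^{i(\langle q,\xi\rangle+f(\xi))/h}\,b(\xi)\,d\xi+O(h^\infty),
\]
where $b$ is supported close to $p_0$ and is uniformly bounded in every $C^k$.
\end{lem}

\begin{proof}
Conjugating by $e^{i\kappa|q|^2/2h}$, we may assume $\kappa=0$. Extend $f$ to a smooth function of compact support, and put $L_i=q_i+(\partial_if)(hD)$. Near $(0,p_0)$ the symbol of $L_i$ vanishes on $\Lambda$, so by Lemma \ref{l:smooth} it lies in the ideal generated by the $P_j-I_j(\mu)$. For any symbol $g$ supported there, we get
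\[
L_i\Op(g)=\sum_j\Op(g_j)\big(\mathcal P_j-I_j(\mu)\big)+h\Op(g')+O(h^\infty),
\]
with $g_j,g'$ supported in the support of $g$. By induction, $\|L_{i_1}\cdots L_{i_k}\Op(\chi)u\|_2\ll_kh^k$. Write the semiclassical Fourier transform of $\Op(\chi)u$ as $e^{if/h}b$. Then $L_i$ acts on $b$ as $ih\partial_i$, so $b$ is bounded in every Sobolev norm. Away from $p_0$ it is negligible.
\end{proof}

\begin{prop}\label{p:local}
Suppose that $\beta\le\beta^*$ at all points of $\Lambda$, for all $\mu\in\Omega$ and all $y_i\ge0$. Then, uniformly in $\eta$ and $\mu\in\Omega$, every solution of \eqref{e:toda} on $B$ satisfies
\[
|u(0)|\ll T^{\beta^*+\eps}\|u\|_{L^2(B)}.
\]
\end{prop}

\begin{proof}
If $|\eta|$ is large, the potential in $\mathcal P_1$ exceeds $|\mu|^2$ on $B$. Then $|u|^2$ is subharmonic, and $|u(0)|\ll\|u\|_{L^2(B)}$. By compactness it remains to treat $(\eta,\mu)$ near a fixed $(\eta_0,\mu_0)$.

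For each of the finitely many points of $\Lambda$ over $q=0$, choose a symbol $\chi_k$ as in Lemma \ref{l:normal}, equal to $1$ near that point. Over a small neighborhood of $q=0$, the system \eqref{e:toda} is elliptic on the support of $1-\sum\chi_k$. Hence
\[
u(0)=\sum_k\Op(\chi_k)u(0)+O(h^\infty)\|u\|_{L^2(B)}.
\]
By Lemmas \ref{l:normal} and \ref{l:uniform}, each term is $\ll T^{r/2-\ma(f)+\eps}\|u\|_{L^2(B)}$.
\end{proof}

\section{Proof of Theorem \ref{t:sing}}

We work at a point $(0,p)\in\Lambda$. By \S\ref{s:toda} we may assume that $G$ is split.

\subsection{Points of full corank}
In the following lemma the root system need not be irreducible.

\begin{lem}\label{l:full}
If $r\le3$, a point of corank $r$ has $p=0$ and $\beta\le r/6$.
\end{lem}

\begin{proof}
Since $\partial_pP_1=2p$, the point has $p=0$. The Hessian of $f$ vanishes, so $f=f(0)+C(\xi)+O(|\xi|^4)$ for a real cubic form $C$. On $\Lambda$ we have $q=-\nabla C(\xi)+O(|\xi|^3)$ and $p=\xi+O(|\xi|^2)$. The quadratic terms of the equation $P_1=|\mu|^2$ give
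\[
|\xi|^2=2\sum_iy_i^2\,\alpha_i(\nabla C(\xi)).
\]
So $\nabla C$ has no non-zero real root.

For $r=1$ this means $C\ne0$. For $r=2$ the three linear factors of $C$ are distinct, because a repeated factor would be real. For $r=3$, a cubic curve with a singularity other than a node has either a unique multiple line or a unique singular point. In both cases it has a real singular point. So the curve $C=0$ has at most nodes.

In each case $C$ has log canonical threshold $r/3$. The threshold of a germ is at least that of its initial form, so $\ma(f)\ge r/3$ by (M2).
\end{proof}

Suppose that some $y_i$ vanishes. Since $\mu$ is regular, $\Lambda$ is locally also a level set of the invariants of $\mathfrak l$. It is therefore the product of a Toda Lagrangian for $[\mathfrak l,\mathfrak l]$, of rank $r'<r$, and a factor on which $p$ is constant. The second factor only adds a non-degenerate quadratic form to $f$. If the corank is $r'$, then $\beta\le r'/6$ by Lemma \ref{l:full}. Otherwise the corank is at most $r-2$, so that $\beta=0$ if $r=2$ and $\beta<1/2$ if $r=3$.

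From now on all $y_i$ are positive.

\subsection{Coordinates}
In this section $a,b,c$ denote positive multiples of the $y_i^2$. In the standard representation $J$ is a symmetric tridiagonal matrix, with the following entries.
\[
\begin{array}{c|c|c}
&\text{diagonal}&\text{squares of the off-diagonal entries}\\ \hline
C_3&(p_1,p_2,p_3,-p_3,-p_2,-p_1)&(a,b,c,b,a)\\
B_3&(p_1,p_2,p_3,0,-p_3,-p_2,-p_1)&(a,b,c/2,c/2,b,a)
\end{array}
\]
The seven-dimensional representation of $G_2$ gives the second row, with $p_1=p_2+p_3$ and $c=4a$.

Put $e=0$ in the first row and $e=1$ in the second. Let $R$ be the product of the squares of the three positive eigenvalues of $J$. Expanding $\det(x-J)$ about its middle, we find
\begin{equation}\label{e:R}
R=w^2+cm^2+e\,bc\,(p_1^2+a),\qquad m=p_1p_2-a,\quad w=p_3m-bp_1.
\end{equation}
The invariants are generated by $\operatorname{tr}J^2$, $\operatorname{tr}J^4$ and $R$ in rank three, and by $\operatorname{tr}J^2$ and $R$ for $G_2$.

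\subsection{Rank three}
Points of corank at most one have $\beta<1/2$. By Lemma \ref{l:full}, it is enough to prove the following.

\begin{prop}
In types $B_3$ and $C_3$ there is no point of corank two.
\end{prop}

\begin{proof}
The invariants are even in $p$, so at such a point $p\ne0$, and the $p$-gradients of $\operatorname{tr}J^4$ and $R$ are multiples of $p$. The first gradient is $8$ times
\[
\big(p_1^3+a(2p_1+p_2),\ \ p_2^3+a(p_1+2p_2)+b(2p_2+p_3),\ \ p_3^3+b(p_2+2p_3)+cp_3\big).
\]
If $p_1=0$, the first entry gives $p_2=0$ and then the second gives $p_3=0$. So by homogeneity we may take $p=(1,u,v)$. Then $m=u-a$ and $w=vm-b$, and the condition on $\operatorname{tr}J^4$ reads
\begin{align}
b(2u+v)&=m(1-u^2),\label{e:1}\\
v^3+b(u+2v)+cv&=v\big(1+a(2+u)\big).\label{e:2}
\end{align}
Write $\nabla_pR=2tp$. The third and second components, and then the first combined with the second, give
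\begin{equation}\label{e:3}
wm=tv,\qquad wv+cm=tu,\qquad b(w-ec)=t(u^2-1).
\end{equation}

If $v=0$, then \eqref{e:2} gives $u=0$, and \eqref{e:1} gives $m=0$ and so $a=0$. Hence $v\ne0$. If $t=0$, the first two equations of \eqref{e:3} give $cm^2=0$ and then $w=0$, whereas $m=0$ means $w=-b$. Hence $t$, $w$ and $m$ are non-zero. Multiply the last equation of \eqref{e:3} by $m$, and use the first together with \eqref{e:1}. This gives
\begin{equation}\label{e:4}
ecm=2ts,\qquad\text{where }s=u+v.
\end{equation}

\emph{Type $C_3$.} Here $v=-u$. From \eqref{e:1} we get $b=m(1-u^2)/u$, so $w=-m/u$ and $t=m^2/u^2$. The second equation of \eqref{e:3} gives $m=u(1+c)$. Thus $a=-uc$ and $b=(1+c)(1-u^2)$. After division by $v$, equation \eqref{e:2} becomes
\[
1+2c-cu^2=1-2uc-cu^2.
\]
So $u=-1$ and $b=0$, a contradiction.

\emph{Type $B_3$.} By \eqref{e:4} and \eqref{e:3} we have $s\ne0$, $cv=2sw$ and $wv=-t(u+2v)$. Multiplying the last equation by $m$ gives $v^2=-m(u+2v)$, that is,
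\begin{equation}\label{e:5}
a(u+2v)=s^2.
\end{equation}
Substitute $cv=2s(vm-b)$ in \eqref{e:2} and simplify with \eqref{e:5}. The result is
\begin{equation}\label{e:6}
bu=v(1+u)(u-1-2a).
\end{equation}
In particular $u\ne-1$. Eliminate $b$ between \eqref{e:1} and \eqref{e:6}, and cancel $1+u$. We obtain
\[
(u-1)s^2=a\big(2v(2u+v)+u(u-1)\big).
\]
By \eqref{e:5} this reduces to $u-1=2u+v$, so $s=-1$. We cannot have $u=1$, since then $u+2v=-3$, contrary to \eqref{e:5}. So \eqref{e:1} gives $b=-m(1+u)=mv$. This says $w=0$, a contradiction.
\end{proof}

\subsection{Type $G_2$}
By Lemma \ref{l:full}, it remains to show that a point of corank one has multiplicity at most $5$ in the fiber \eqref{e:fiber}, for then $\beta\le\frac12-\frac16$. Such a point has $p\ne0$. After scaling, the conic on which $\operatorname{tr}J^2$ is constant is parametrized by
\[
p_1=z+z^{-1},\qquad p_2=-\omega z-\bar\omega z^{-1},\qquad p_3=-\bar\omega z-\omega z^{-1},\qquad\omega=e^{2\pi i/3}.
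\]
Then $w=z^3+(a\bar\omega-b)z+\cdots$ and $m=-\omega z^2+\cdots$. By \eqref{e:R}, $R$ is the even Laurent polynomial
\[
R=z^6+(6a\bar\omega-2b)z^4+\cdots+z^{-6}.
\]
So the fiber is the zero set of a monic sextic in $z^2$ with constant term $1$. A root $\zeta$ of multiplicity six would satisfy $\zeta^6=1$ and $\zeta=b/3+ae^{i\pi/3}$. But the argument of this number lies strictly between $0$ and $\pi/3$. This completes the proof of Theorem \ref{t:sing}.\qed

\section{Reduction of the upper bounds to local estimates}

\subsection{Collars}
For $a\in A$ with all $\alpha_i(a)\ge1$, define the collar
\[
\mathcal C_R(a)=\Gamma_N\backslash Na\exp(B_R)\subset\Gamma_N\backslash S.
\]
Its volume is $\asymp\delta(a)^{-1}$. By the Siegel property \cite{Bo}, the fibers of $\mathcal C_R(a)\to\Gamma\backslash S$ have bounded size, uniformly in $a$.

Finitely many rational translates of a Siegel set cover $\Gamma\backslash S$. Conjugating $\Gamma$, it is enough to treat one Siegel set. For a fixed large $R$, it is covered by the collars $\mathcal C_R(a)$ with all $\alpha_i(a)\in\{1,2,4,\dots\}$. Put
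\[
\mathcal D(a)=T^r\prod_{\alpha>0}\max(T,\alpha(a))^{m_\alpha}.
\]

\begin{lem}\label{l:density}
For $z\in\mathcal C_R(a)$ and $\phi\in\mathcal B(T)$ we have
\begin{equation}\label{e:density}
|\phi(z)|^2\ll\mathcal D(a)\,\|\phi\|^2_{L^2(\mathcal C_{R+1}(a))},\qquad\sum_{\phi\in\mathcal B(T)}|\phi(z)|^2\ll\mathcal D(a).
\end{equation}
The right derivatives of $\phi$ of order $k$ are $O_k(T^k\mathcal D(a)^{1/2})$ on $\mathcal C_R(a)$.
\end{lem}

\begin{proof}
Let $k_T\ge0$ be a smooth radial bump on $S$ of mass one and radius $\eps_0/T$. For small $\eps_0$, the spherical function with parameter $\nu_\phi$ is within $1/2$ of $1$ on its support. So $\phi*k_T=t_\phi\phi$ with $|t_\phi|\ge1/2$.

Let $K_z$ be the bump centered at $z$, summed over $\Gamma_N$. Then $t_\phi\phi(z)=\langle\phi,K_z\rangle$ on $\Gamma_N\backslash S$, and
\[
\|K_z\|_2^2\ll T^{r+d}\,\#\{\gamma\in\Gamma_N:\operatorname{dist}(z,\gamma z)\le2\eps_0/T\}.
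\]
If $z\in nA$, then for such $\gamma$ the $\alpha$-component of $\Ad(n^{-1})\log\gamma$ is $O(\alpha(a)/T)$. The vectors $\log\gamma$ lie in a direct sum of lattices in the root spaces. Choosing their components in order of increasing height, we find $\ll\prod\max(1,\alpha(a)/T)^{m_\alpha}$ possibilities. Thus $\|K_z\|_2^2\ll\mathcal D(a)$.

The first bound in \eqref{e:density} now follows from Cauchy--Schwarz. The second follows from Bessel's inequality, applied to the image of $K_z$ on $\Gamma\backslash S$. For the last claim, differentiate $k_T$ in $\phi=t_\phi^{-1}\phi*k_T$, and use \eqref{e:density} on a larger collar.
\end{proof}

Write $\alpha(a)=T^{\alpha(v)}$ with $v\in\fa$, and recall that $E(v)=\sum m_\alpha|\alpha(v)-1|$. Combining the two bounds in \eqref{e:density} gives
\begin{equation}\label{e:collar}
T^{-\dim S}\sum_{\phi\in\mathcal B(T)}\sup_{\mathcal C_R(a)}|\phi|^2\ll T^{-r-d}\,\frac{\mathcal D(a)^2}{\delta(a)}=T^{r+E(v)}.
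\end{equation}

\subsection{Rapid decay}
The next lemma is a quantitative form of a classical estimate of Harish-Chandra \cite{HC}.

\begin{lem}\label{l:average}
Let $\mathfrak v$ be an ideal of $\fn$ which is a sum of root spaces, and let $Y$ be the least $\alpha(a)$ among its roots. Let $V=\exp\mathfrak v$, and let $\phi_V(z)$ be the average of $\phi(xz)$ over $x\in(\Gamma\cap V)\backslash V$. Then on $\mathcal C_R(a)$ we have
\[
\phi-\phi_V\ll_k(T/Y)^k\,\mathcal D(a)^{1/2}.
\]
\end{lem}

\begin{proof}
Represent $z$ by $g\in na\exp(B_R)$ with $n$ bounded. For $X\in\mathfrak v$ we have $|\Ad(g^{-1})X|\ll|X|/Y$. By Lemma \ref{l:density}, the derivatives of order $k$ of $x\mapsto\phi(xg)$ along left-invariant vector fields are $\ll(T/Y)^k\mathcal D(a)^{1/2}$. On the compact manifold $(\Gamma\cap V)\backslash V$, a function of mean zero is bounded in terms of its first derivatives, and these again have mean zero. Iterating gives the result.
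\end{proof}

\subsection{The abelian part}
Let $\mathcal Q\subset\fa$ be the cube $0\le\alpha_i(v)\le1$. Let $\mathcal Q'$ be the subset on which $\alpha(v)\le1$ for some non-simple positive root. Let $E^*$ and $E'$ be the maxima of $E$ on $\mathcal Q$ and $\mathcal Q'$.

\begin{prop}\label{p:upper}
With $\beta^*$ as in Proposition \ref{p:local}, we have
\[
\mathcal M(T)^2\ll T^\eps\big(T^{E^*+2\beta^*}+T^{E'+r}\big).
\]
\end{prop}

\begin{proof}
Call a quantity negligible if it is $O(T^{-k})$ for every $k$. Such errors may be summed over $\mathcal B(T)$, which has $O(T^{\dim S})$ elements \cite{Do}.

Suppose that the largest simple root satisfies $\alpha_i(a)>T^{1+\eps}$. Apply Lemma \ref{l:average} to the unipotent radical of the $i$-th maximal parabolic subgroup. Then $\phi_V=0$ and $Y=\alpha_i(a)$, while $\mathcal D(a)\le Y^{O(1)}$. So $\phi$ is negligible, uniformly on all such collars.

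There remain $O((\log T)^r)$ collars, with $v\in(1+\eps)\mathcal Q$. If $v\in(1+\eps)\mathcal Q'$, then \eqref{e:collar} contributes $T^{E'+r+O(\eps)}$.

Otherwise every non-simple positive root has $\alpha(a)>T^{1+\eps}$, so $\phi-\phi_{N'}$ is negligible by Lemma \ref{l:average}. For $a'\in a\exp(B_R)$, expand
\[
\phi_{N'}(na')=\sum_\psi\psi(n)\phi_\psi(a')
\]
over the characters of the torus $\Gamma_NN'\backslash N$. Right differentiation by $X\in\fg_{\alpha_i}$ multiplies $\phi_\psi(a')$ by $i\ell_i(X)\alpha_i(a')$. By the derivative bound in Lemma \ref{l:density}, the terms with some $|\ell_i|\alpha_i(a)>T^{1+\eps}$ have negligible sum. The number of remaining terms is
\[
\ll T^{O(\eps)}\prod_{\alpha>0}\max(1,T/\alpha(a))^{m_\alpha}=T^{O(\eps)-r}\,\mathcal D(a)/\delta(a).
\]
Each $\phi_\psi$ is a $\psi$-equivariant eigenfunction. Proposition \ref{p:local}, followed by Bessel's inequality on $\Gamma_N\backslash N$, gives
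\[
\sum_\psi|\phi_\psi(a')|^2\ll T^{2\beta^*+\eps}\sum_\psi\int_B|\phi_\psi(a'e^q)|^2dq\ll T^{2\beta^*+\eps}\,\delta(a)\,\|\phi\|^2_{L^2(\mathcal C_{R+1}(a))}.
\]
By Cauchy--Schwarz, the first bound in \eqref{e:density} is thus improved by the factor $T^{2\beta^*-r+O(\eps)}$, up to a negligible error. So is \eqref{e:collar}, and the collar contributes $T^{E^*+2\beta^*+O(\eps)}$.
\end{proof}

\subsection{The upper bound in Theorem \ref{t:split}}
We may take $\beta^*=r/2$, so it suffices to show that $E^*=2c(G)$. As $E$ is convex, we need only examine the vertices of $\mathcal Q$. Let $v$ be a vertex and $I=\{i:\alpha_i(v)=0\}$. Let $d_I$ be the number of positive roots spanned by $I$, and write $\sum_{\alpha>0}\alpha=\sum n_i\alpha_i$. Then
\[
2c(G)-E(v)=\sum_{i\in I}n_i-2d_I.
\]

Let $\mathsf h$ be the Coxeter number. A chain of roots from $\alpha_i$ to the highest root shows that $n_i\ge\mathsf h-1$. If $I$ is a proper subset, each of its components has Coxeter number at most $\mathsf h-1$. So $2d_I\le(\mathsf h-1)|I|$, and the difference is non-negative.

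If $I$ is everything, the difference is $\hgt(G)-2d=\frac12\sum e_j(e_j-3)$, where the $e_j$ are the exponents of $W$. Their mean is $\mathsf h/2$, so the sum is non-negative when $\mathsf h\ge6$. It is zero for $A_4$. The remaining types are the four that we excluded.\qed

\subsection{The upper bound in Theorem \ref{t:exact}}
By Theorem \ref{t:sing} we may take $\beta^*=r/6$. Since $r\le3$, it suffices to show that $E^*=2c(G)$ and $E'\le2c(G)-2$. The set $\mathcal Q'$ is the union of the polytopes $\mathcal Q\cap\{\alpha\le1\}$, over the roots $\alpha$ of height two. Again we need only examine vertices.

In rank three, let $E_1,E_2,E_3$ be the sums of $|\alpha(v)-1|$ over the roots $v_i$, over the roots $v_i\pm v_j$ with $i<j$, and over the roots $2v_i$. Then $E=m_1E_1+m_2E_2+m_3E_3$, with $m_2\ge1$. The values of $(E_1,E_2,E_3)$ are as follows, with columns indexed by $(v_1-v_2,v_2-v_3)$.
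\[
\begin{array}{c|cccc}
&(1,1)&(0,1)&(1,0)&(0,0)\\ \hline
v_3=1&(3,10,9)&(2,8,7)&(1,6,5)&(0,6,3)\\
v_3=1/2&(5/2,7,6)&(3/2,5,4)&(3/2,3,2)&(3/2,3,0)\\
v_3=0&(2,4,5)&(1,2,3)&(2,2,3)&(3,6,3)
\end{array}
\]
For $B_3$ and $BC_3$, the entry $(3,10,9)$ gives $2c(G)$, and all other relevant vertices are among the remaining eleven entries. For $C_3$ we have $m_1=0$ and $m_3\ge1$. The entry $(5/2,7,6)$ gives $2c(G)$, and the other vertices are the remaining entries of the last two rows. In both cases no component increases and $E$ drops by at least $2$.

For $G_2$, the sums over the short and the long roots are $(3,7)$ at the vertex giving $2c(G)$. At the other three vertices they are $(1,5)$, $(1,1)$ and $(3,3)$.\qed

\section{Proof of the lower bounds in Theorems \ref{t:exact} and \ref{t:split}}

We prove that $\mathcal M(T)\gg T^{c(G)+\beta_0}$, with no restriction on the root system. Note that $-1\in W$ in Theorem \ref{t:exact}.

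\subsection{Cuspidal projections}
Let $\psi$ be a character of $\Gamma_NN'\backslash N$. Consider functions $F$ of the form \eqref{e:Fu}, with $u\in C_c^\infty(B)$ and all $\alpha_i(a)\asymp T$. Put $P_F(z)=\sum_{\gamma\in\Gamma_N\backslash\Gamma}F(\gamma z)$. By the Siegel property, $\|P_F\|_2\ll\|F\|_2\asymp\|u\|_2$. We use one further fact from reduction theory \cite{Bo}: for large $T$, an element of $\G(\Q)$ with bounded denominators that maps a point of $Na\exp(B_R)$ into this set lies in $\mathbf P$.

\begin{lem}\label{l:cusp}
Suppose that $\Gamma=\G(\Z)$ with $\G$ a Chevalley group, or replace $\Gamma$ by a suitable subgroup of finite index. Then there is a character $\psi$, with all $\ell_i\ne0$, such that for large $T$ and all $F$ as above,
\[
\sum_{\phi\in\mathcal B}|\langle P_F,\phi\rangle|^2\gg\|F\|_2^2.
\]
\end{lem}

\begin{proof}
\emph{Subgroups of finite index.} This is the device behind the simple trace formula. Let $\Gamma_1\subset\Gamma$ be neat and of finite index, so that $\Gamma_1\cap\mathbf P=\Gamma_1\cap N$. For a large prime $\pp$, the group $\Gamma_1$ maps onto $\G(\F_\pp)$. Likewise $\Gamma_1\cap\mathbf V$ maps onto $\mathbf V(\F_\pp)$ for the unipotent radical $\mathbf V$ of every rational parabolic subgroup, since there are finitely many $\Gamma_1$-classes of these. Replace $\Gamma$ by the kernel of reduction on $\Gamma_1$. Then $\G(\F_\pp)$ acts on $L^2(\Gamma\backslash S)$, and functions that transform under a cuspidal representation of $\G(\F_\pp)$ are cuspidal.

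By \cite{DL} there is a generic cuspidal representation $\pi$ of $\G(\F_\pp)$. Its restriction to $\mathbf N(\F_\pp)$ contains a character trivial on $\mathbf N'(\F_\pp)$. Choose $\psi$, with all $\ell_i\ne0$, so that $\Gamma_1\cap N$ acts on $P_F$ through this character. The translates of $P_F$ by distinct cosets of $\mathbf N(\F_\pp)$ have disjoint supports. So $P_F$ is the standard cyclic vector of an induced representation containing $\pi$. Its $\pi$-isotypic part therefore has a fixed positive proportion of its norm.

\emph{Chevalley groups.} We use the operator of \cite{LV}. Fix a prime $\pp$, put $K_\pp=\G(\Z_\pp)$, and identify $\Gamma\backslash S$ with $\G(\Z[1/\pp])\backslash(S\times\G(\Q_\pp)/K_\pp)$. Let $\psi\psi_\pp$ be the standard character of $N\times\mathbf N(\Q_\pp)$. Let $f_\pp$ be supported on $\mathbf N(\Q_\pp)K_\pp$, with $f_\pp(nk)=\psi_\pp(n)$. Then $P_F$ is the Poincar\'e series of $F\otimes f_\pp$.

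Take $z\in Na\exp(B_R)$ and $g$ in a fixed compact subset of $\G(\Q_\pp)$. Only elements of $\mathbf P$ contribute to $P_F(z,g)$, and only central ones contribute to its $\psi\psi_\pp$-coefficient. That coefficient is thus a positive constant times $F(z)f_\pp(g)$.

Let $\mathcal X=-\mathcal X$ be a finite $W$-stable set of non-zero cocharacters, containing a multiple of each fundamental coweight. For $\tau\in\mathcal X$ let $\tau_\pp$ and $\tau_\infty$ be the two components of $\tau(\pp)$. The $W\times W$-invariant group ring element
\[
\prod_{\tau,\tau'\in\mathcal X}(1-\tau_\pp\tau'_\infty)
\]
is the Satake transform of an operator $\aleph=\sum_\varpi T_\varpi A_\varpi$. Here $T_\varpi$ is convolution with the characteristic function of $K_\pp\varpi(\pp)K_\pp$, for $\varpi$ dominant, and $A_\varpi$ is convolution with a compactly supported bi-$K$-invariant distribution. As in \cite[\S4]{LV}, the function $\aleph P_F$ is cuspidal, because $\tau_\pp\tau_\infty$ acts trivially on the constant term along the parabolic subgroup defined by $\tau$. The eigenvalues of $\aleph$ on Hecke--Maass cusp forms are bounded. So it suffices to show that $\|\aleph P_F\|_2\gg\|F\|_2$.

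Order the cocharacters by a generic linear form that is positive on the positive coroots. The highest $\pp$-adic exponent in the product is $\varpi_0=|\mathcal X|\sum_{\tau>0}\tau$. Its coefficient is $\pm1$, because $\sum\tau'=0$. Hence $A_{\varpi_0}$ is a non-zero scalar, and every other $\varpi$ that occurs is lower than $\varpi_0$. For those $\varpi$, the set $\mathbf N(\Q_\pp)\varpi_0(\pp)$ does not meet $K_\pp\varpi(\pp)K_\pp$. For $\varpi=\varpi_0$ the intersection is $\mathbf N(\Z_\pp)\varpi_0(\pp)$. So $T_\varpi f_\pp(\varpi_0(\pp))$ is non-zero exactly when $\varpi=\varpi_0$.

Since $A_\varpi P_F=P_{A_\varpi F}$, the $\psi\psi_\pp$-coefficient of $\aleph P_F$ at $(z,\varpi_0(\pp))$ is a fixed non-zero multiple of $F(z)$. The Siegel property now gives $\|F\|_2\ll\|\aleph P_F\|_2$.
\end{proof}

\subsection{Quasimodes}
Let $\mu$ vary in a small ball in the interior of $\Omega$. Choose $y_i>0$ and $p_0$, continuous in $\mu$, with $(0,p_0)\in\Lambda$. If $-1\in W$, take $p_0=0$ by Lemma \ref{l:rest}, and put $\sigma=h^{2/3}$. Otherwise put $\sigma=h^{1/2}$. Define $a$ by $h\alpha_i(a)|\ell_i|=y_i$, and let $F$ correspond to
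\[
u(q)=e^{i\langle p_0,q\rangle/h}\chi(q/\sigma)
\]
for a fixed non-zero $\chi\in C_c^\infty(B)$.

Under the substitution $q=\sigma x$, the operator $hD$ acts on $\chi$ as $p_0+(h/\sigma)D_x$. Taylor expansion of the symbol gives
\[
\|(\mathcal P_j-I_j(\mu))u\|_2\ll\sigma\|u\|_2.
\]
When $p_0=0$ we use here that $P_j$ has no term linear in $p$, and that $(h/\sigma)^2=\sigma$. By Bessel's inequality,
\[
\sum_{\phi\in\mathcal B}|I_j(h\nu_\phi)-I_j(\mu)|^2\,|\langle P_F,\phi\rangle|^2\ll\sigma^2\|F\|_2^2.
\]
So Lemma \ref{l:cusp} remains true with the sum restricted to the set $\mathcal B_\mu$ of forms satisfying $|I_j(h\nu_\phi)-I_j(\mu)|\le C\sigma$ for all $j$, where $C$ is a large constant. The numbers $I_j(h\nu_\phi)$ are real, and $(I_j)$ is a local diffeomorphism at $\mu$. Hence, modulo $W$, each such $h\nu_\phi$ is real and within $O(\sigma)$ of $\mu$. In particular $\mathcal B_\mu\subset\mathcal B(T)$.

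Now $|\langle P_F,\phi\rangle|\ll\|F\|_1\|\phi\|_\infty$, with $\|F\|_1\asymp T^{-\hgt(G)/2}\sigma^r$ and $\|F\|_2^2\asymp\sigma^r$. Therefore
\[
\sum_{\phi\in\mathcal B_\mu}\|\phi\|_\infty^2\gg T^{\hgt(G)}\sigma^{-r}.
\]
We can choose $\gg\sigma^{-r}$ values of $\mu$ for which the $\mathcal B_\mu$ are disjoint. It follows that
\[
\mathcal M(T)^2\gg T^{\hgt(G)-d-r}\sigma^{-2r}=T^{2c(G)+2\beta_0}.
\]
This completes the proofs of Theorems \ref{t:exact} and \ref{t:split}.\qed

\section{Proof of Theorems \ref{t:jacquet} and \ref{t:main}}

\subsection{Proof of Theorem \ref{t:jacquet}}
Write $\nu=T\mu$. It suffices to prove the bound along a subsequence of any given sequence with $T\to\infty$, so we may assume that $\mu\to\mu_0$. Choose the $y_i$ as in Lemma \ref{l:rest} if $-1\in W$, and $y_i=1$ otherwise. Let $u$ correspond to $F=T^{d/2}W_\nu$ under \eqref{e:Fu}. Since $\delta(a)\asymp T^{\hgt(G)}$, we must show that $\sup|u|\gg T^{\beta_0}$ on some fixed compact set.

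We use two known properties of $W_\nu$. First, $u\ll T^{O(1)}$ on compact sets \cite[Proposition 5.1]{BT}. Second, for fixed $\nu$, as all $\alpha_i(q)\to-\infty$ we have
\begin{equation}\label{e:free}
u(q)=\sum_{w\in W}c_we^{i\langle w\nu,q\rangle}+o(1),\qquad|c_w|\asymp1,
\end{equation}
and this may be differentiated. It is the expansion of the Jacquet integral in fundamental solutions \cite{Ja,Ha}. Up to a constant, $T^{-d/2}|c_w|$ is the absolute value of Harish-Chandra's $c$-function at $\nu$, which is $\asymp T^{-d/2}$.

\emph{The free region.} Let $(e_k)$ be a homogeneous basis of the polynomials on $\fa$ over the $W$-invariants, with $e_1=1$, and put $U=(e_k(hD)u)_k$. Choose $H\in\fa$ with all $\alpha_i(H)<0$ and with the numbers $\langle H,w\mu_0\rangle$ distinct. Using \eqref{e:toda} to reduce orders, we get a system
\[
\langle H,hD\rangle U=MU,
\]
where $M$ is a matrix polynomial in $\eta(q)$, $h$ and $\mu$. It is independent of $h$ when $\eta=0$. So $M=M_0+O(h|\eta(q)|)$ for bounded $\eta(q)$, where $M_0$ is its value at $h=0$.

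Each point $(q,p)\in\Lambda$ gives an eigenvector $(e_k(p))_k$ of $M_0$, with eigenvalue $\langle H,p\rangle$. Let $\mathcal O$ be the set of $q$ with $|\eta(q)|<\eps_0$. For small $\eps_0$ there are $|W|$ real points of $\Lambda$ over each $q\in\mathcal O$, close to the $w\mu$. So $M_0$ is smoothly diagonalizable on $\mathcal O$, with real eigenvalues.

In this eigenbasis, the logarithmic derivative of $|U|$ along the ray $q+sH$ is $O(|\eta(q+sH)|)$, which is integrable over $s>0$. Comparing with \eqref{e:free}, we get $|U|\asymp1$ on $\mathcal O$. Thus $u$ is bounded on $\mathcal O$. By elliptic estimates for $\mathcal P_1$, its $L^2$-norm on any fixed ball in $\mathcal O$ is $\gg1$. This proves the theorem when $-1\notin W$.

\emph{The point of rest.} Suppose $-1\in W$. The flows carry every point of $\Lambda$ to a point over $\mathcal O$. By the elliptic and propagation estimates \cite[Appendix E]{DZ}, the function $u$ is therefore bounded in $L^2$ on every compact set. Along a subsequence it has a non-zero semiclassical measure. This measure is supported on the limiting $\Lambda$ and is invariant under the flows, so it has a positive smooth density.

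Apply Lemma \ref{l:normal} at $(0,0)$, with $\kappa=0$ and with $\chi=1$ near that point. Along a further subsequence $b$ converges uniformly, and near $0$ the limit of $|b|^2d\xi$ is the semiclassical measure. Hence $|b(0)|\gg1$.

The point has corank $r$, so $f(\xi)=f(0)+O(|\xi|^3)$. Apply to $\Op(\chi)u$ a smooth non-negative Fourier cutoff to $|\xi|\le\eps_0h^{1/3}$, and evaluate at $q=0$. The phase is nearly constant on this set, so the result has size $h^{-r/2}h^{r/3}$. Both operators are uniformly bounded on $L^\infty$. Therefore $\sup_B|u|\gg h^{-r/6}$.\qed

\subsection{Proof of Corollary \ref{c:every}}
Let $\pi$ be the representation of $\Sp_{2r}(\mathbb A)$ generated by $\phi$, and let $\psi$ be the standard character. Since $\nu_\phi$ is real, the Arthur parameter of $\pi$ is generic. It is an isobaric sum $\Pi$, on $\mathrm{GL}_{2r+1}$, of distinct self-dual cuspidal representations of orthogonal type \cite{Ar}.

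Automorphic descent \cite{GRS} provides a $\psi$-generic cuspidal representation with parameter $\Pi$. At every place, the $\psi$-generic member of the local packet is the spherical one. By multiplicity one for $\Sp_{2r}$ \cite{Ar}, the descent is $\pi$ itself, and $\pi$ is orthogonal to all cusp forms whose $\psi$-Whittaker function vanishes identically.

For such $\pi$, tempered at infinity, the formula conjectured in \cite{LM} is proved in \cite{LMM}. At level one it reads
\[
\Big|\int_{\Gamma_N\backslash N}\phi(ng)\overline{\psi(n)}\,dn\Big|^2=\frac{C}{2^{k}L(1,\pi,\Ad)}\int_N\langle\pi(ng)\phi,\pi(g)\phi\rangle\,\overline{\psi(n)}\,dn .
\]
Here $C>0$ depends only on the measures, the integer $k$ is bounded in terms of $r$, and $L$ is the finite $L$-function. The regularized integral on the right is a constant times $|W_{\nu_\phi}(g)|^2$ \cite[\S2]{LM}. So Theorem \ref{t:jacquet} gives
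\begin{equation}\label{e:LM}
\|\phi\|_\infty\gg T^{c(G)+r/6}\,L(1,\pi,\Ad)^{-1/2}.
\end{equation}

The function $L(s,\pi,\Ad)=L(s,\Pi,\wedge^2)$ is entire of finite order, satisfies a functional equation, and has no zeros in $\operatorname{Re}s>1$ \cite{GS,Gr}. Its logarithm is bounded for $\operatorname{Re}s\ge3$. We argue as in Li \cite{Li}. The convexity bound, the Borel--Carath\'eodory lemma and the three circles theorem give $L(s,\pi,\Ad)\ll(T+|s|)^\eps$ on $\operatorname{Re}s=1+\eps$. By Phragm\'en--Lindel\"of, $L(1,\pi,\Ad)\ll T^{O(\eps)}$.

Finally, $d=r^2$ and $\hgt(G)=r(r+1)(4r-1)/6$, so $c(G)+r/6=r(4r^2-3r+1)/12$.\qed

\subsection{Proof of Theorem \ref{t:main}}
For $r=3$ we have $c(G)+r/6=7$. By Corollary \ref{c:every}, the lower bound holds for every $\phi\in\mathcal B(T)$ once $T$ is large. By Theorem \ref{t:exact},
\[
\sum_{\phi\in\mathcal B(T)}\|\phi\|_\infty^2\ll T^{26+\eps}.
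\]
A form violating the upper bound contributes $\gg T^{14+4\eps}$ to this sum. So there are $O(T^{12-\eps})$ such forms.\qed

\end{document}
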